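\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{A Dvoretzky Theorem for Integer Polynomials and Applications to Small Fractional Parts in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}

\begin{document}
\maketitle

\begin{abstract}
We show that any system of integer polynomials of height $H$ in sufficiently many variables becomes a function of $t_1^2+\cdots+t_n^2$ on a rank-$n$ sublattice with a basis of size $O(H^\epsilon)$. This extends to all degrees the theorems of Birch and Schmidt on forms of odd degree.

From this theorem and its proof we obtain optimal results on small fractional parts in many variables. For $s\geq s_0(k,\epsilon)$ and any real $\alpha_1,\ldots,\alpha_s$, there are integers $0\leq x_i\leq N$, not all zero, with $\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k\|=O(N^{-k+\epsilon})$. The exponent $k$ is best possible, whereas earlier exponents tend to $2$. We also show that the exponent for arbitrary forms of degree $2k$ in many variables is exactly twice the exponent for $\alpha y^k$ in one variable.
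\end{abstract}

\section{Introduction}

\subsection{Small Fractional Parts}

Let $\|\alpha\|$ be the distance from $\alpha$ to the nearest integer. Given a class of real polynomials $P$ without constant term, a classical problem is to find the largest $\theta$ for which
\begin{equation}\label{ProblemEqn}
\min_{x\in\Z^s,\ 0<|x|\leq N}\|P(x)\|=O(N^{-\theta+\epsilon})
\end{equation}
uniformly over the class. This is the subject of the books of Schmidt \cite{SchmidtBook} and Baker \cite{BakerBook}. We study the limit of this exponent as the number $s$ of variables grows.

Two cases have been understood since 1980. For quadratic forms the limit is $2$, by work of Schinzel, Schlickewei and Schmidt \cite{SSS}. For forms of odd degree it is infinite, by a theorem of Schmidt \cite{SchmidtOdd}. The most studied of the remaining cases is that of an additive form $\alpha_1x_1^k+\cdots+\alpha_sx_s^k$ in non-negative variables (which is no restriction when $k$ is even). Here the exponent is at most $k$, and the best lower bounds that we know of, due to Baker \cite{Baker00,Baker16}, tend to $2$ as $s\rightarrow\infty$. We prove that the limit is $k$. We also find the limit for systems of additive polynomials, and we reduce the problem for arbitrary polynomials, with no loss, to a problem in one variable of half the degree.

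\subsection{Positivity and Radial Restrictions}

Birch \cite{Birch} proved that rational forms of odd degree in enough variables vanish on a rational subspace of any given dimension. Schmidt \cite{SchmidtOdd} proved that this subspace can be spanned by very short integer vectors, and his result on (\ref{ProblemEqn}) comes from this. In even degree there need not be any zeros, since the form could be a power of a sum of squares. We show that on a suitable sublattice with a very short basis, this example is the only one.

\begin{defn}
A polynomial in $t=(t_1,\ldots,t_n)$ is \emph{radial} if it equals $g(t_1^2+\cdots+t_n^2)$ for a polynomial $g$ in one variable. The \emph{height} of a polynomial or a matrix is the largest absolute value of its coefficients or entries.
\end{defn}

Thus a radial form of odd degree is zero, and a radial form of degree $2k$ is a multiple of $(t_1^2+\cdots+t_n^2)^k$.

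\begin{thm}[The Radial Restriction Theorem]\label{MainThm}
Let $d,r,n$ be positive integers and let $\epsilon>0$. There is an $s_0=s_0(d,r,n,\epsilon)$ with the following property. Let $P_1,\ldots,P_r$ be integer polynomials in $s\geq s_0$ variables, of degree at most $d$ and height at most $H$, where $H\geq1$. Then there is an $s\times n$ integer matrix $V$ of rank $n$ and height $O_{d,r,n,\epsilon}(H^\epsilon)$ such that every $P_j(Vt)$ is radial.
\end{thm}

Rounding the coefficients gives a version for real polynomials. For forms of odd degree it is Schmidt's theorem.

\begin{cor}\label{RealCor}
Let $d,r,n$ be positive integers and let $E>0$. Let $P_1,\ldots,P_r$ be real polynomials in $s\geq s_0(d,r,n,E)$ variables, of degree at most $d$ and height at most $1$. For every $N\geq1$ there are an $s\times n$ integer matrix $V$ of rank $n$ and height $O_{d,r,n,E}(N)$, and real polynomials $g_j$, such that
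$$
P_j(Vt)-g_j(t_1^2+\cdots+t_n^2)
$$
has height $O_{d,r,n,E}(N^{-E})$ for each $j$. The power $y^\nu$ occurs in $g_j(y)$ only if $P_j$ has a monomial of degree $2\nu$.
\end{cor}

The statement that a real form in many variables is radial on some \emph{real} subspace is a polynomial analogue of Dvoretzky's theorem. It is known as the Gromov--Milman conjecture \cite{Milman}, and was proved by Dol'nikov and Karasev \cite{DK}. Their proof rests on a Borsuk--Ulam theorem, and so gives neither a rational subspace nor a bound on heights. We use an arithmetic argument in place of the topological one, and keep the averaging over rotations that appears in \cite{Milman,DK}.

\begin{rmk}
The numbers of variables produced by our proofs are very large, and we make no attempt to estimate them. Our results concern the limiting exponents, and do not supersede known bounds for small $s$.
\end{rmk}

\subsection{Applications of the Main Theorem}

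The first application uses the main step in the proof of Theorem \ref{MainThm}. Consider $r$ sums of the shape $\varphi_1(x_1)+\cdots+\varphi_s(x_s)$ in non-negative variables, in which every monomial has degree between $\kappa$ and $k$. Theorem \ref{AdditiveThm} shows that the limiting exponent for making all $r$ of them small modulo $1$ is exactly $\kappa/r$. A single additive form is the case $\kappa=k$, $r=1$.

Theorem \ref{GeneralThm} treats arbitrary polynomials. It shows that the limiting exponent for forms of degree $2k$ is twice the exponent in Heilbronn's problem on $\|\alpha y^k\|$. In particular, every real quartic form in enough variables satisfies (\ref{ProblemEqn}) with $\theta=8/7$. Heilbronn's problem itself remains open, so in this case we identify the exponent without finding its numerical value.

Finally, Theorem \ref{CongruenceThm} determines for each modulus $m$, up to a factor $m^\epsilon$, how large the least solution of a system of homogeneous congruences in many variables can be. It sharpens a theorem of Schmidt \cite{SchmidtCong}.

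\subsection{Overview of the Paper}

Section \ref{BasicSec} fixes notation and states the three published theorems on which we rely. Theorem \ref{MainThm} and Corollary \ref{RealCor} are proved in Section \ref{MainSec}. Sections \ref{AdditiveSec}, \ref{GeneralSec} and \ref{CongruenceSec} contain the three applications, each with an account of earlier work. Section \ref{ConclusionSec} lists some remaining questions.

\section{Basic Results and Notation}\label{BasicSec}

\subsection{Basic Notation}

For a vector $x$ we write $|x|$ for the maximum norm and $|x|_2$ for the Euclidean norm, and we put $\|x\|=\max_j\|x_j\|$. Implied constants may depend on the fixed parameters of the statement being proved, such as $d,r,n$ and $\epsilon$. They never depend on the coefficients of the polynomials, or on the size parameters $H,N,X,Y$ and $m$. We always have $H\geq1$.

Since surplus variables can be set to zero, a statement asserted for all $s\geq s_0$ need only be proved for one value of $s$. We may also assume throughout that $\epsilon<1$.

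\subsection{Additive Equations with Signs}

Our main input is the following theorem. It holds for even as well as odd $k$, because the signs are among the unknowns.

\begin{thm}[Schmidt \cite{SchmidtSigns}]\label{SchmidtThm}
Let $k$ be a positive integer, let $\epsilon>0$, and let $s$ be sufficiently large in terms of $k$ and $\epsilon$. For any integers $a_1,\ldots,a_s$ of absolute value at most $H$, there are signs $\sigma_i\in\{\pm1\}$ and integers $x_i$, not all zero, with $|x_i|\leq H^\epsilon$ and
$$
\sigma_1a_1x_1^k+\cdots+\sigma_sa_sx_s^k=0.
$$
\end{thm}

\subsection{Simultaneous Sums of Powers}

The results of this subsection and the next are needed only in Section \ref{AdditiveSec}. The first is Kamke's extension of the Hilbert--Waring theorem.

\begin{thm}[Kamke \cite{Kamke}]\label{KamkeThm}
For each $k\geq2$ there are positive integers $L,D$ and real numbers $B>0$ and $0<u_\nu<v_\nu$ $(2\leq\nu\leq k)$ with the following property. If $y_1,\ldots,y_k$ are multiples of $D$ with $y_1>B$ and $u_\nu y_1^\nu<y_\nu<v_\nu y_1^\nu$ for $2\leq \nu\leq k$, then the system
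$$
z_1^\nu+\cdots+z_L^\nu=y_\nu\qquad(1\leq\nu\leq k)
$$
has a solution in non-negative integers.
\end{thm}

\begin{cor}\label{KamkeCor}
Let $k\geq2$ and $1\leq\kappa\leq k$. There are positive constants $\gamma_\nu$, $\rho$ and $Y_0\geq1$, depending only on $k$, such that the following holds. Suppose that $Y\geq Y_0$ and that the integers $n_\kappa,\ldots,n_k$ satisfy
\begin{equation}\label{BoxEqn}
|n_\nu-\gamma_\nu Y^\nu|\leq\rho Y^\nu\qquad(\kappa\leq\nu\leq k).
\end{equation}
Then there are integers $0\leq z_1,\ldots,z_L\leq Y$, not all zero, with $\sum_l z_l^\nu=Dn_\nu$ for $\kappa\leq\nu\leq k$.
\end{cor}
\begin{proof}
Take $\gamma_1=1/(2D)$ and $\gamma_\nu=(u_\nu+v_\nu)/(2^{\nu+1}D)$ for $\nu\geq2$. If $Y_0\geq1/\rho$, we can choose integers $n_\nu$ for $\nu<\kappa$ so that (\ref{BoxEqn}) holds for all $1\leq\nu\leq k$. For $\rho$ small and $Y_0$ large, the numbers $y_\nu=Dn_\nu$ satisfy the hypotheses of Theorem \ref{KamkeThm}, and $0<y_1\leq Y$. Since $\sum_l z_l=y_1$, the solution has the required size.
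\end{proof}

\subsection{Transference}

For a lattice $\Lambda\subset\R^\ell$ of full rank, let $\Lambda^*$ be the set of $w$ with $w\cdot\Lambda\subset\Z$. We use the following quantitative form of Kronecker's theorem.

\begin{thm}[Khintchine \cite{Khintchine}; see also \cite{Hastad}]\label{TransferThm}
For each $\ell$ there is a $c_\ell>0$ such that, for every lattice $\Lambda\subset\R^\ell$ of full rank and every $\xi\in\R^\ell$, some non-zero $w\in\Lambda^*$ satisfies
$$
\|w\cdot \xi\|\geq c_\ell\,|w|_2\,\dist(\xi,\Lambda),
$$
where the distance is Euclidean.
\end{thm}

\section{Proof of the Radial Restriction Theorem}\label{MainSec}

\subsection{Overview of the Proof}

As in Birch's diagonalization method \cite{Birch}, we split the variables into many blocks and use induction on the degree. A monomial of degree at most $d$ either has degree $d$ in a single block, or has degree less than $d$ in every block. The terms of the second kind cannot in general be made to vanish. However, the inductive hypothesis lets us make them depend only on the Euclidean norms of the blocks. They then stay radial when we identify the blocks with one another by arbitrary similarities.

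It remains to choose the similarities so as to deal with a sum of unrelated forms, one for each block. If these forms were all the same, we could average over a finite set of rational orthogonal matrices. The main step is to make them the same, by merging blocks with small integer multipliers. This is done in Section \ref{EqualSec}. The averaging and the cross terms are treated in Sections \ref{AverageSec} and \ref{CrossSec}.

\subsection{The Equalization Lemma}\label{EqualSec}

Fix exponents $k_1,\ldots,k_R\in\{1,\ldots,d\}$. For a positive integer $c$ and $a\in\Z^R$, let $c*a$ be the vector obtained by multiplying the $j$th coordinate of $a$ by $c^{k_j}$ for each $j$. This operation is additive in $a$, and $c*(c'*a)=(cc')*a$. The aim of this subsection is the following statement, in which no signs occur.

\begin{prop}\label{EqualProp}
For all positive integers $d,R,L$ and all $\epsilon>0$, there is an $M$ with the following property. For any $a_1,\ldots,a_M\in\Z^R$ with $|a_i|\leq H$, there are disjoint non-empty sets $I_1,\ldots,I_L\subset\{1,\ldots,M\}$ and positive integers $c_i=O(H^\epsilon)$ such that
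$$
\sum_{i\in I_1}c_i*a_i=\sum_{i\in I_2}c_i*a_i=\cdots=\sum_{i\in I_L}c_i*a_i.
$$
\end{prop}

We first extend Theorem \ref{SchmidtThm} to systems.

\begin{lem}\label{SignLem}
For all $d,R$ and $\epsilon>0$, there is an $M$ such that for any $a_1,\ldots,a_M\in\Z^R$ with $|a_i|\leq H$, there are a non-empty set $I$, signs $\sigma_i$ and positive integers $c_i=O(H^\epsilon)$ with $\sum_{i\in I}\sigma_i(c_i*a_i)=0$.
\end{lem}
\begin{proof}
For $R=1$, apply Theorem \ref{SchmidtThm}, take $I=\{i:x_i\neq0\}$ and $c_i=|x_i|$, and adjust the signs.

For $R>1$, let $M'$ be the number required for $R-1$ coordinates and exponent $\epsilon/(2d)$. Let $M''$ be the number required for one coordinate and exponent $\epsilon/4$. Divide $M=M'M''$ indices into $M''$ groups of size $M'$. In the $g$th group we find a non-empty sum $b_g=\sum_i\sigma_i(c_i*a_i)$ whose first $R-1$ coordinates vanish, with $c_i=O(H^{\epsilon/(2d)})$. Then $|b_g|=O(H^2)$. The case $R=1$, applied to the last coordinates of the $b_g$, gives a non-empty relation $\sum_g\sigma'_g(e_g*b_g)=0$ with $e_g=O(H^{\epsilon/2})$. Expanding it gives the required relation, with signs $\sigma'_g\sigma_i$ and multipliers $e_gc_i$.
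\end{proof}

\begin{proof}[Proof of Proposition \ref{EqualProp}]
First let $L=2$. Apply Lemma \ref{SignLem} to each of two disjoint groups of indices. If both signs occur in one of the two relations, let $I_1$ and $I_2$ be its sets of positive and negative terms. Otherwise each group contains a non-empty set on which $\sum c_i*a_i=0$, and we take these two sets.

It now suffices to pass from $L$ to $2L$, since surplus sets can be discarded. Let $M'$ be the number required for $L$ sets and exponent $\epsilon/(2d)$. Let $M''$ be the number required for two sets and exponent $\epsilon/4$. Again use $M''$ groups of $M'$ indices. In the $g$th group we obtain disjoint non-empty sets $I_{g,1},\ldots,I_{g,L}$, multipliers $c_i=O(H^{\epsilon/(2d)})$ and a vector $b_g$ such that
$$
\sum_{i\in I_{g,l}}c_i*a_i=b_g\qquad(1\leq l\leq L).
$$
Since $|b_g|=O(H^2)$, there are disjoint non-empty sets $J_1,J_2$ of groups and multipliers $e_g=O(H^{\epsilon/2})$ for which $\sum_{g\in J_1}e_g*b_g=\sum_{g\in J_2}e_g*b_g$. Call this vector $b$. Give each index $i\in I_{g,l}$ the multiplier $e_gc_i=O(H^\epsilon)$. The $2L$ sets
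$$
\bigcup_{g\in J_u}I_{g,l}\qquad(u=1,2,\quad 1\leq l\leq L)
$$
are disjoint and non-empty, and the weighted sum over each of them is $b$.
\end{proof}

\subsection{Averaging over Rational Rotations}\label{AverageSec}

The next lemma is a form of the convexity argument behind Hilbert's identities \cite{Hilbert}. Its real version is used in \cite{Milman,DK}.

\begin{lem}\label{AverageLem}
For all positive integers $n$ and $d$, there are integer $n\times n$ matrices $U_1,\ldots,U_L$, each a positive multiple of an orthogonal matrix, such that $\sum_{l=1}^LF(U_lt)$ is radial for every form $F$ of degree $d$ in $n$ variables.
\end{lem}
\begin{proof}
Let $W$ be the space of these forms, with the basis of monomials. For an orthogonal matrix $U$, let $T_U$ be the operator $F\mapsto F\circ U$ on $W$. Let $\Pi=\int T_U\,dU$, where $dU$ is the Haar probability measure on the orthogonal group. If $d$ is odd then $\Pi=0$. If $d$ is even then $\Pi F$ is $|t|_2^d$ times the mean of $F$ on the unit sphere. Monomials have rational means, so in both cases $\Pi$ is a rational matrix whose image consists of radial forms.

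Let $\Sigma$ be the set of $T_U$ with $U$ rational and orthogonal. Such $U$ are dense in the orthogonal group, because every orthogonal matrix is a product of reflections, and every reflection is a limit of reflections in rational vectors. We claim that $\Pi$ lies in the convex hull of $\Sigma$. If not, there is an affine function $f$ with $f(\Pi)=0$ that is non-negative on $\Sigma$ and positive at some point of $\Sigma$. By density, $U\mapsto f(T_U)$ is then a continuous non-negative function, not identically zero, with integral $f(\Pi)=0$. This is impossible.

Hence $\Pi$ is a convex combination of finitely many elements of $\Sigma$. The possible weights form a non-empty polytope defined over the rationals, so we may take them rational. Repeating matrices as needed, we obtain $\Pi=L^{-1}\sum_{l=1}^LT_{U_l}$ with each $U_l$ rational and orthogonal. Finally, multiply the $U_l$ by a common denominator.
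\end{proof}

\subsection{The Cross Terms}\label{CrossSec}

Let $\mathcal{S}(e)$ be the assertion of Theorem \ref{MainThm} for polynomials of degree at most $e$, for all $r,n$ and $\epsilon$. Constants are radial, so $\mathcal{S}(0)$ holds. We use superscripts to label blocks of variables.

\begin{lem}\label{CrossLem}
Assume $\mathcal{S}(e)$, and let $M,r,n$ and $\epsilon>0$ be given. There is an $s$ with the following property. Let $G_1,\ldots,G_r$ be integer polynomials of height at most $H$ in $M$ blocks $x^1,\ldots,x^M$ of $s$ variables each, having degree at most $e$ in each block separately. Then there are $s\times n$ integer matrices $V_1,\ldots,V_M$, of rank $n$ and height $O(H^\epsilon)$, such that each $G_j(V_1t^1,\ldots,V_Mt^M)$ is a polynomial in $|t^1|_2^2,\ldots,|t^M|_2^2$.
\end{lem}
\begin{proof}
We use induction on $M$, the case $M=1$ being $\mathcal{S}(e)$. Let $s'$ be the block size required for $M-1$ blocks, $r(e+1)$ polynomials and exponent $\epsilon/2$. In each of the first $M-1$ blocks, set all but $s'$ of the variables to zero.

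Expand the $G_j$ in monomials in the surviving variables of those blocks. The coefficients are at most $r(e+1)^{(M-1)s'}$ polynomials in $x^M$, of degree at most $e$ and height at most $H$. This number does not depend on $s$. So if $s\geq s'$ is large enough, $\mathcal{S}(e)$ provides a matrix $V_M$ of rank $n$ and height $O(H^{\epsilon/(e+1)})$ that makes all of them radial. Thus
$$
G_j(x^1,\ldots,x^{M-1},V_Mt^M)=\sum_{\nu=0}^eG_{j,\nu}(x^1,\ldots,x^{M-1})\,|t^M|_2^{2\nu}.
$$
Here $G_{j,\nu}$ is the coefficient of $(t^M_1)^{2\nu}$ on the left. It is therefore an integer polynomial of height $O(H^2)$, with degree at most $e$ in each block. The inductive hypothesis, applied to the $G_{j,\nu}$, gives $V_1,\ldots,V_{M-1}$ of height $O(H^\epsilon)$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{MainThm}]
We assume $\mathcal{S}(d-1)$ and prove $\mathcal{S}(d)$. The parameters are chosen in the following order.
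\begin{itemize}
\item Let $U_1,\ldots,U_L$ be given by Lemma \ref{AverageLem} for $n$ and $d$.
\item Let $M$ be given by Proposition \ref{EqualProp} for this $L$, for $R=r\binom{n+d-1}{d}$, and for the exponent $\epsilon/4$.
\item Let $s'$ be the block size given by Lemma \ref{CrossLem} for $e=d-1$, for $M,r,n$, and for the exponent $\epsilon/(2d)$.
\end{itemize}
Take $s=Ms'$, and divide the variables into blocks $x^1,\ldots,x^M$ of size $s'$. Write
$$
P_j=\sum_{i=1}^MF_{j,i}(x^i)+G_j(x^1,\ldots,x^M),
$$
where $F_{j,i}$ consists of the monomials of degree $d$ that involve only the $i$th block. Then $G_j$ has degree at most $d-1$ in each block. Lemma \ref{CrossLem} gives matrices $V_i$ of rank $n$ and height $O(H^{\epsilon/(2d)})$, and polynomials $g_j$, such that
\begin{equation}\label{BlockEqn}
P_j(V_1t^1,\ldots,V_Mt^M)=\sum_{i=1}^MF_{j,i}(V_it^i)+g_j\big(|t^1|_2^2,\ldots,|t^M|_2^2\big).
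\end{equation}

Let $a_i\in\Z^R$ list the coefficients of the $r$ forms $F_{j,i}(V_it)$, so that $|a_i|=O(H^2)$. Apply Proposition \ref{EqualProp} with $k_1=\cdots=k_R=d$. We obtain disjoint non-empty sets $I_l$, positive integers $c_i=O(H^{\epsilon/2})$, and forms $\Phi_j$ of degree $d$ such that
$$
\sum_{i\in I_l}c_i^dF_{j,i}(V_it)=\Phi_j(t)\qquad(1\leq j\leq r,\quad 1\leq l\leq L).
$$
Now substitute $t^i=c_iU_lt$ for $i\in I_l$, and $t^i=0$ for all other $i$. The first term on the right of (\ref{BlockEqn}) becomes $\sum_l\Phi_j(U_lt)$, which is radial by Lemma \ref{AverageLem}. The second term is radial because each $|t^i|_2^2$ is a constant multiple of $|t|_2^2$.

The matrix $V$ of the whole substitution has $i$th block $c_iV_iU_l$ for $i\in I_l$, and its other blocks are zero. Its height is $O(H^\epsilon)$. It has rank $n$ because $I_1$ is non-empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{RealCor}]
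Let $H=\lceil N^{E+d}\rceil$, and let $P_j^*$ be obtained by rounding down the coefficients of $HP_j$. Theorem \ref{MainThm} with $\epsilon=1/(E+d)$ gives $V$ of height $O(N)$ and polynomials $g_j$ with $H^{-1}P_j^*(Vt)=g_j(|t|_2^2)$. The polynomial $P_j-H^{-1}P_j^*$ has height at most $1/H$, so its composition with $V$ has height $O(N^d/H)=O(N^{-E})$. The last assertion holds because rounding introduces no new monomials.
\end{proof}

\section{Application to Additive Forms and Polynomials}\label{AdditiveSec}

\subsection{Previous Work}

Consider (\ref{ProblemEqn}) for $\alpha_1x_1^k+\cdots+\alpha_sx_s^k$, with the $x_i$ non-negative. Cook \cite{Cook} obtained the exponent $s/2^{k-1}$ for $s\leq2^{k-1}$. Baker \cite{Baker00,Baker16} treated larger $s$, with exponents that tend to $2$. For $k\geq6$, Yeon \cite{Yeon} reached the exponent $1$ with only $k(k+1)/2$ variables. He also obtained the exponent $1$ for sums $\varphi_1(x_1)+\cdots+\varphi_s(x_s)$ in which the degrees of the monomials form a proper subset of $\{1,\ldots,k\}$. Systems of additive forms were studied by Liu \cite{Liu} and by Baker and Harman \cite{BH}, who obtained the limiting exponent $2/r$ for $r$ quadratic forms. For the related problem of an additive congruence modulo $m$, Baker \cite{Baker83} found solutions of size $m^{1/k+\epsilon}$ in many variables.

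We determine the limiting exponent for all of these additive families.

\begin{thm}\label{AdditiveThm}
Let $1\leq\kappa\leq k$ and $r\geq1$ be integers, let $\epsilon>0$, and let $s\geq s_0(k,r,\epsilon)$. For $1\leq i\leq s$ let
$$
\varphi_i(x)=\sum_{\nu=\kappa}^k\alpha_{i,\nu}x^\nu,\qquad\alpha_{i,\nu}\in\R^r.
$$
Then for every $N\geq1$ there are integers $0\leq x_1,\ldots,x_s\leq N$, not all zero, such that
$$
\|\varphi_1(x_1)+\cdots+\varphi_s(x_s)\|=O_{k,r,\epsilon}(N^{-\kappa/r+\epsilon}).
$$
For no value of $s$ does such a bound hold with an exponent larger than $\kappa/r$.
\end{thm}

\subsection{Sums of Identical Polynomials}

Proposition \ref{EqualProp} will reduce the theorem to the case in which all the $\varphi_i$ are equal. We treat that case first.

\begin{prop}\label{IdenticalProp}
For each $k$ there is an $L$ with the following property. Let $1\leq\kappa\leq k$, let $\varphi(z)=\sum_{\nu=\kappa}^k\beta_\nu z^\nu$ with $\beta_\nu\in\R^r$, and let $X\geq1$. Then there are integers $0\leq z_1,\ldots,z_L\leq X$, not all zero, with
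$$
\|\varphi(z_1)+\cdots+\varphi(z_L)\|=O_{k,r}(X^{-\kappa/r}).
$$
\end{prop}

When $\kappa=k$, which is the case of additive forms, this is immediate. Dirichlet's theorem gives $1\leq y\leq X^k$ with $\|y\beta_k\|=O(X^{-k/r})$, and by the Hilbert--Waring theorem \cite{Hilbert} $y$ is a sum of $L$ non-negative $k$th powers. When several degrees occur, the power sums must have compatible sizes, so we have an inhomogeneous problem. We use the following alternative.

\begin{lem}\label{AlternativeLem}
There is a constant $C=C(k,r)\geq1$ such that for all $b_\kappa,\ldots,b_k\in\R^r$ and all $Y,\delta>0$, one of the following holds.
\begin{enumerate}
\item There are integers $n_\nu$ satisfying (\ref{BoxEqn}) with $\|\sum_\nu n_\nu b_\nu\|\leq\delta$.
\item There are $h\in\Z^r$ with $|h|_2\leq C/\delta$ and real numbers $\omega_\nu$, not all zero, such that $\omega_\nu\equiv h\cdot b_\nu\pmod 1$ and $|\omega_\nu|\leq CY^{-\nu}$ for all $\nu$.
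\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda$ be the lattice of vectors
$$
\left(\Big(\frac{n_\nu}{\rho Y^\nu}\Big)_\nu,\ \frac1\delta\Big(\sum_\nu n_\nu b_\nu-p\Big)\right),\qquad n_\nu\in\Z,\quad p\in\Z^r,
$$
and let $\xi=((\gamma_\nu/\rho)_\nu,0)$. If $\dist(\xi,\Lambda)\leq1$, the first alternative holds. Otherwise Theorem \ref{TransferThm} gives $w\in\Lambda^*$ with $|w|_2=O(1)$ and $w\cdot \xi\neq0$. The elements of $\Lambda^*$ are the vectors $((-\rho Y^\nu\omega_\nu)_\nu,\delta h)$ with $h\in\Z^r$ and $\omega_\nu\equiv h\cdot b_\nu\pmod1$. The bound on $|w|_2$ gives the bounds on $h$ and $\omega_\nu$, and $w\cdot \xi\neq0$ shows that some $\omega_\nu$ is non-zero.
\end{proof}

Whenever the second alternative occurs, we perturb the $b_\nu$ so that the approximate relation becomes exact, and pass to a smaller scale. We keep track of the cost through a determinant, in the spirit of Schmidt's determinant argument \cite{SchmidtBook}.

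\begin{proof}[Proof of Proposition \ref{IdenticalProp}]
We may assume that $k\geq2$. Take $L,D,Y_0$ from Theorem \ref{KamkeThm} and Corollary \ref{KamkeCor}, and put
$$
b_\nu=D\beta_\nu,\qquad A=C^r\max(Y_0^\kappa,2C),\qquad\delta=(AX^{-\kappa})^{1/r}.
$$
If $\delta>1$ then $X$ is bounded and $z=(1,0,\ldots,0)$ will do, so assume $\delta\leq1$. By Corollary \ref{KamkeCor}, it is enough to find $Y\in[Y_0,X]$ and integers $n_\nu$ satisfying (\ref{BoxEqn}) with $\|\sum_\nu n_\nu b_\nu\|=O(\delta)$.

At stage $i$ of the construction we have linearly independent vectors $h_1,\ldots,h_i\in\Z^r$. Let $\Delta_i\geq1$ be the volume of the parallelepiped that they span, with $\Delta_0=1$, and define $Y_i>0$ by
$$
Y_i^\kappa=X^\kappa(\delta/C)^i\Delta_i.
$$
We also have vectors $b_\nu^{(i)}\in\R^r$, and we maintain the conditions
\begin{equation}\label{InvariantEqn}
Y_i\leq X,\qquad h_u\cdot b_\nu^{(i)}\in\Z\quad(u\leq i),\qquad Y_i^\nu\,|b_\nu-b_\nu^{(i)}|_2\leq i\delta.
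\end{equation}
They hold at stage $0$ with $b_\nu^{(0)}=b_\nu$. Since $i\leq r$ and $\delta/C\leq1$, we always have $Y_i^\kappa\geq AC^{-r}\Delta_i$. Hence
\begin{equation}\label{ScaleEqn}
Y_i\geq Y_0\qquad\textrm{and}\qquad CY_i^{-\kappa}<1/\Delta_i.
\end{equation}

Apply Lemma \ref{AlternativeLem} to the $b_\nu^{(i)}$ with $Y=Y_i$. In the first alternative we have $n_\nu=O(Y_i^\nu)$. Then (\ref{InvariantEqn}) gives $\|\sum_\nu n_\nu b_\nu\|=O(\delta)$, and we are finished.

Suppose that the second alternative holds. We claim that $h$ is not in the real span of $h_1,\ldots,h_i$. The integer points of this span form a lattice of determinant at least $1$, so the group generated by $h_1,\ldots,h_i$ has index $q\leq\Delta_i$ in it. If $h$ were in the span, then $qh\cdot b_\nu^{(i)}$ would be an integer, and so would $q\omega_\nu$. But $|\omega_\nu|\leq CY_i^{-\kappa}<1/q$ by (\ref{ScaleEqn}). Every $\omega_\nu$ would then vanish, which is a contradiction.

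In particular $i<r$. Put $h_{i+1}=h$, and let $h'\neq0$ be the component of $h$ orthogonal to $h_1,\ldots,h_i$. Then $\Delta_{i+1}=\Delta_i|h'|_2$, so
$$
(Y_{i+1}/Y_i)^\kappa=\delta|h'|_2/C\leq1.
$$
Define $b_\nu^{(i+1)}=b_\nu^{(i)}-\omega_\nu h'/|h'|_2^2$. This vector has integer inner product with each of $h_1,\ldots,h_{i+1}$. As $\nu\geq\kappa$, we also have
$$
Y_{i+1}^\nu\,|b_\nu^{(i+1)}-b_\nu^{(i)}|_2\leq\frac{C}{|h'|_2}\left(\frac{Y_{i+1}}{Y_i}\right)^\nu\leq\frac{C}{|h'|_2}\left(\frac{Y_{i+1}}{Y_i}\right)^\kappa=\delta.
$$
Together with $Y_{i+1}\leq Y_i$, this proves (\ref{InvariantEqn}) at stage $i+1$. The second alternative is impossible at stage $r$, so the first must occur at some stage.
\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{AdditiveThm}]
We may assume that $\alpha_{i,\nu}\in[0,1)^r$. Put $\eta=\epsilon/k$ and $H=\lceil N^{2k}\rceil$. Let $a_{i,\nu}\in\Z^r$ be obtained by rounding down the coordinates of $H\alpha_{i,\nu}$. For $0\leq x_i\leq N$ we have
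\begin{equation}\label{RoundEqn}
\sum_i\varphi_i(x_i)=H^{-1}\sum_{i,\nu}a_{i,\nu}x_i^\nu+O(N^{-k}).
\end{equation}

Let $L$ be as in Proposition \ref{IdenticalProp}. We apply Proposition \ref{EqualProp} with exponent $\eta/(2k)$ to the vectors $a_i=(a_{i,\kappa},\ldots,a_{i,k})$, where $c*a_i$ multiplies $a_{i,\nu}$ by $c^\nu$. We take $s$ to be the number $M$ that it requires. This gives disjoint non-empty sets $I_1,\ldots,I_L$, positive integers $c_i\leq C_1N^\eta$ with $C_1=O(1)$, and vectors $\beta_\nu\in\R^r$ such that
$$
H^{-1}\sum_{i\in I_l}c_i^\nu a_{i,\nu}=\beta_\nu\qquad(\kappa\leq\nu\leq k,\quad1\leq l\leq L).
$$

Let $X=N^{1-\eta}/C_1$. If $X<1$ then $N$ is bounded and the result is trivial. Otherwise choose $z_1,\ldots,z_L$ by Proposition \ref{IdenticalProp} for $\varphi(z)=\sum_\nu\beta_\nu z^\nu$. Put $x_i=c_iz_l$ for $i\in I_l$, and $x_i=0$ for all other $i$. These integers lie in $[0,N]$ and are not all zero. By (\ref{RoundEqn}),
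$$
\Big\|\sum_i\varphi_i(x_i)\Big\|\leq\Big\|\sum_l\varphi(z_l)\Big\|+O(N^{-k})=O(N^{-(1-\eta)\kappa/r})=O(N^{-\kappa/r+\epsilon}).
$$

To see that the exponent is optimal, fix any $s$. Let $Q=\lfloor(sN^\kappa)^{1/r}\rfloor+1$ and take $\varphi_i(x)=x^\kappa(Q^{-1},\ldots,Q^{-r})$ for every $i$. For any permitted $x$, the integer $y=\sum_ix_i^\kappa$ satisfies $1\leq y<Q^r$. So there is a $1\leq j\leq r$ such that $Q^{j-1}$ divides $y$ and $Q^j$ does not. Then $\|y/Q^j\|\geq1/Q\geq\frac12s^{-1/r}N^{-\kappa/r}$.
\end{proof}

\section{Application to General Forms of Even Degree}\label{GeneralSec}

\subsection{Background}

\begin{defn}
Let $K$ be a finite set of positive integers. A polynomial map to $\R^r$ has \emph{type $K$} if the degree of each of its monomials lies in $K$.

Let $\theta(K,r)$ be the supremum of the $\theta\geq 0$ for which there is an $s$ such that
$$
\min_{x\in\Z^s,\ 0<|x|\leq N}\|P(x)\|=O(N^{-\theta}),
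$$
uniformly over $N\geq1$ and maps $P:\R^s\rightarrow\R^r$ of type $K$.

Let $\tau(K,r)$ be the supremum of the $\tau\geq 0$ such that
$$
\min_{y\in\Z,\ 1\leq y\leq Y}\|g(y)\|=O(Y^{-\tau}),
$$
uniformly over $Y\geq1$ and maps $g:\R\rightarrow\R^r$ of type $K$. In particular $\tau(\emptyset,r)=\infty$.
\end{defn}

Heilbronn's problem is to find $\tau_k=\tau(\{k\},1)$. One has $\tau_k\leq1$, and equality is conjectured. Heilbronn \cite{Heilbronn} proved that $\tau_2\geq1/2$, and Zaharescu \cite{Zaharescu} improved this to $4/7$. Danicic's bound $\tau_k\geq2^{1-k}$ holds for all $k$ (see \cite{BakerBook}). Baker \cite{Baker16} proved $\tau_k\geq1/(k(k-1))$ for $k\geq6$, and Wooley \cite{Wooley} proved $\tau_k\geq1/(k\log k+O(k\log\log k))$.

Restricting a form to a coordinate axis shows that $\theta(\{2k\},1)\geq\tau_{2k}$, which gives $1/8$ for quartic forms by Danicic's bound. The true relation between the two problems is as follows.

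\subsection{The Exponent in Many Variables}

\begin{thm}\label{GeneralThm}
Let $K$ be a non-empty finite set of positive integers, and let $K'=\{\nu:2\nu\in K\}$. Then for every $r\geq 1$,
$$
\theta(K,r)=2\tau(K',r).
$$
\end{thm}
\begin{proof}
Suppose that the exponent $\theta$ is valid in $s$ variables, and let $g$ have type $K'$. Then $P(x)=g(|x|_2^2)$ has type $K$. For $Y\geq s$, apply the hypothesis with $N=\sqrt{Y/s}$. We get an integer $y=|x|_2^2$ in $[1,Y]$ with $\|g(y)\|=O(Y^{-\theta/2})$. Hence $\theta(K,r)\leq2\tau(K',r)$.

Conversely, suppose that the exponent $\tau$ is valid for type $K'$. Let $0<\eta<1$ and $d=\max K$. Let $P$ have type $K$, and reduce its coefficients modulo $1$. Apply Corollary \ref{RealCor} with $n=4$, with $E=(d+2\tau)/\eta$, and with $N^\eta$ in place of $N$. If $s$ is large enough, we obtain a matrix $V$ of rank $4$ and height at most $C_2N^\eta$, where $1\leq C_2=O(1)$. We also obtain a map $g$ of type $K'$ such that
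$$
|P(Vt)-g(|t|_2^2)|=O(N^{-2\tau})\qquad\textrm{whenever }|t|\leq N.
$$
Let $Y=(N^{1-\eta}/(4C_2))^2$. We may assume that $Y\geq1$, since otherwise $N$ is bounded. Choose $1\leq y\leq Y$ with $\|g(y)\|=O(Y^{-\tau})$. By Lagrange's theorem, $y=|t|_2^2$ for some $t\in\Z^4$. Then $x=Vt$ is non-zero, $|x|\leq4C_2N^\eta\sqrt Y=N$, and $\|P(x)\|=O(N^{-2\tau(1-\eta)})$. Letting $\eta\rightarrow0$ completes the proof.
\end{proof}

Inserting the bounds for $\tau_k$ quoted above gives the following.

\begin{cor}
Let $\epsilon>0$. Every real form of degree $2k$ in $s\geq s_0(k,\epsilon)$ variables satisfies (\ref{ProblemEqn}) with $\theta=2\tau_k$. In particular, one may take $\theta=8/7$ in degree $4$, $\theta=1/2$ in degree $6$, $\theta=2/(k(k-1))$ for $k\geq6$, and $\theta=(2-o(1))/(k\log k)$ as $k\rightarrow\infty$. The limiting exponent in degree $2k$ equals $2$ if and only if $\tau_k=1$.
\end{cor}

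\section{Application to Small Solutions of Congruences}\label{CongruenceSec}

Schmidt \cite{SchmidtCong} proved that a system of forms in enough variables has a non-zero solution modulo $m$ of size $O(m^{1/2+\epsilon})$. The case of one quadratic form is in \cite{SSS}. Theorem \ref{MainThm} gives a short proof of Schmidt's result, together with the correct bound for each individual modulus. For $m=\prod p^{e_p}$, let $m_k=\prod p^{\lceil e_p/k\rceil}$. Thus $m$ divides $y^k$ if and only if $m_k$ divides $y$.

\begin{thm}\label{CongruenceThm}
Let $F_1,\ldots,F_r$ be integer forms of positive degrees at most $d$ in $s\geq s_0(d,r,\epsilon)$ variables. Let $k\geq1$, and suppose that every even degree among them is at least $2k$. Then for every $m\geq1$ there is a non-zero $x\in\Z^s$ with
$$
F_1(x)\equiv\cdots\equiv F_r(x)\equiv0\pmod m,\qquad|x|=O_{d,r,\epsilon}(m_k^{1/2}m^\epsilon).
$$
On the other hand, every non-zero solution of $(x_1^2+\cdots+x_s^2)^k\equiv0\pmod m$ has $|x|\geq(m_k/s)^{1/2}$.
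\end{thm}
\begin{proof}
Reduce the coefficients modulo $m$, and apply Theorem \ref{MainThm} with $H=m$ and $n=4$. Each $F_j(Vt)$ is either zero or an integer multiple of $|t|_2^{2\nu}$ for some $\nu\geq k$. Choose $t\in\Z^4$ with $|t|_2^2=m_k$, and take $x=Vt$. For the last assertion, $|x|_2^2$ must be a positive multiple of $m_k$.
\end{proof}

For example, quartic forms in enough variables have a common zero modulo $p^2$ of size $O(p^{1/2+\epsilon})$. For this modulus the bound of \cite{SchmidtCong} does not improve on the trivial solution $(p,0,\ldots,0)$.

\section{Conclusion}\label{ConclusionSec}

In many variables, the exponent for small fractional parts is now known for additive forms and polynomials. For general forms of even degree, Theorem \ref{GeneralThm} shows that any further improvement is equivalent to an improvement in Heilbronn's problem. The main question left open is the rate at which these limits are approached. Our argument applies Theorem \ref{SchmidtThm} many times, and gives no useful information about this. It would be interesting to know whether additive forms of degree $k$ in $s$ variables have exponent at least $k-O_k(1/s)$.

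\end{document}
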